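\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{epigraph}
\usepackage{hyperref}

\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\ol}{\overline}
\newcommand{\simto}{\xrightarrow{\sim}}

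\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{construction}[subsubsection]{Construction}
\numberwithin{equation}{subsection}

\begin{document}

\title[Invertible monoidal dg categories of infinite order]{Abelian varieties and invertible monoidal dg categories of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over an algebraically closed field of characteristic zero, the group of Morita classes of invertible monoidal dg categories has infinite rank. Independent classes are given by sheaves on the fourth power of an elliptic curve with complex multiplication, under a twisted convolution. Morita equivalences are allowed to be arbitrary presentable bimodules, with no hypothesis of compact generation.

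It follows that the \'etale local triviality of derived Azumaya algebras has no analogue for monoidal dg categories, and that infinitely many inequivalent invertible three-dimensional field theories with this target have the same partition function.
\end{abstract}

\maketitle

\tableofcontents

\epigraph{``Well! I've often seen a cat without a grin,'' thought Alice; ``but a grin without a cat!''}{Lewis Carroll, \emph{Alice's Adventures in Wonderland}}

\section{Introduction}

\subsection{Motivation}

\subsubsection{} Over an algebraically closed field $k$, invertible objects of linear algebra are scarce. An invertible complex is a shift of $k$. By Wedderburn's theorem, an algebra which is invertible up to Morita equivalence is a matrix algebra. To\"en \cite{To} proved the same for dg algebras, and deduced that derived Azumaya algebras over a commutative ring are \'etale locally trivial. Stefanich \cite{St} removed the hypothesis of compact generation: every invertible presentable dg category over $k$ is equivalent to $\Vect$.

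\subsubsection{} The next case is that of monoidal dg categories. Call such a category $\sA$ \emph{invertible} if $\sA\otimes\sB$ is Morita equivalent to $\Vect$ for some monoidal dg category $\sB$. The Morita classes of invertible monoidal dg categories form an abelian group, which we denote by $\Br_2(k)$. There are general criteria for invertibility \cite{BJSS, BV, SSS}, but they leave open the basic question of whether $\Br_2(k)$ vanishes. Its semisimple counterpart does: the only invertible fusion category is the trivial one, by the multiplicativity of Frobenius--Perron dimension.

\subsubsection{} The question has a meaning in topology. By the cobordism hypothesis \cite{Lu}, $\Br_2(\bC)$ is the group of invertible framed three-dimensional field theories with values in monoidal dg categories. The partition function defines a homomorphism
\begin{equation}\label{eq:partition}
\Br_2(\bC)\to\Hom(\pi_3^s,\bC^\times)\simeq\bZ/24 .
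\end{equation}
Hopkins has proposed that in a universal target for field theories the corresponding map should be bijective; see \cite{FH}, and \cite{Ka} for a related proposal. Freed, Scheimbauer and Teleman \cite{FST} construct such a target by adjoining new objects to fusion supercategories. In their bosonic version the group of invertible objects is $\bZ/6$. So even if $\Br_2(\bC)$ is nonzero, one may ask whether it is detected by \eqref{eq:partition}, or is at least a torsion group.

In this paper we answer these questions in the negative.

\subsection{Statement of Results}

\subsubsection{} Let $A$ be an abelian variety and $\varphi:A\to A^\vee$ a homomorphism. Pulling back the Poincar\'e bundle gives a line bundle $\sP^\varphi$ on $A\times A$. Let $\sH(A,\varphi)$ be the category $\QCoh(A)$ with the product
\[
F*G=m_*\big((F\boxtimes G)\otimes\sP^\varphi\big),
\]
where $m$ is the group law. This is the convolution category of Polishchuk's Heisenberg groupoid \cite{P1}. It is invertible whenever $\psi=\varphi-\varphi^\dagger$ is an isomorphism, where $\varphi^\dagger$ is the dual homomorphism (Proposition \ref{prop:invertible}).

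\subsubsection{} For every prime $D\equiv1\pmod 4$ we will specify an elliptic curve $E_D$ over $\ol\bQ$ with complex multiplication by $\bZ[\sqrt{-D}]$, and a homomorphism $\varphi_D$ as above for $A_D=E_D^4$ (Construction \ref{con:examples}). Write $\sH_D=\sH(A_D,\varphi_D)$. Our main result is:

\begin{theorem}\label{thm:main}
Let $k$ be any field containing $\ol\bQ$. The classes of the categories $\sH_D$ are linearly independent over $\bZ$ in $\Br_2(k)$.
\end{theorem}

\subsubsection{} Every nonzero commutative $\ol\bQ$-algebra maps to a field. Hence no positive tensor power of $\sH_D$ becomes Morita trivial over such an algebra. In particular, invertible monoidal dg categories need not be locally trivial, even for the fpqc topology.

\subsubsection{} The value of an invertible theory on a closed framed $d$-manifold depends, up to equivalence, only on its class in $\pi_d^s$. For $d=1,2,3$ this group is killed by $24$. Applying the theorem to the categories $\sH_D^{\otimes24}$, we get:

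\begin{corollary}
The invertible framed three-dimensional field theories valued in monoidal dg categories over $\bC$, whose values on all closed manifolds of positive dimension are trivial, form a group of infinite rank.
\end{corollary}

\subsection{Examples}

\subsubsection{The hyperbolic case} Let $A=B\times B^\vee$, and let $\sP^\varphi$ pair the first coordinate of one point with the second coordinate of the other. Then $\sH(A,\varphi)$ acts on $\QCoh(B)$ by translations and by tensoring with line bundles, and is identified with $\End(\QCoh(B))$. This is the Schr\"odinger representation of \cite{P1}, and the class in $\Br_2(k)$ is zero.

\subsubsection{The case of the $E_8$ lattice} Take $D=5$. Identifying $A_5$ with its dual, we may take
\[
\psi=2\sqrt{-5}+\begin{pmatrix}0&-1&-3&-3\\1&0&-3&3\\3&3&0&-1\\3&-3&1&0\end{pmatrix}.
\]
On $H_1(A_5(\bC);\bZ)$ this defines an even unimodular definite form of rank $8$, so up to sign it is the $E_8$ lattice. Thus $\sH_5$ is an algebraic relative of the categorical torus attached to that lattice in \cite{FHLT}.

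Since the form is definite, $A_5$ has no Lagrangian abelian subvariety, and there is no Schr\"odinger representation. The content of Theorem \ref{thm:main} is that no other dg category can take its place.

\subsection{Miscellania}

\subsubsection{} Here is the plan of the proof. Suppose that $\sH\simeq\sM\otimes\sM^\vee$, where $\sH$ is a product of squares of our categories and their inverses. We know almost nothing about $\sM$. It need not have compact objects, so it cannot be spread out or reduced modulo a prime.

We reduce $\sH$ instead. In characteristic $2$ the elliptic curves become supersingular, and $\sH$ becomes $\QCoh(B\times B)$ for an abelian variety $B$. We lift $t$-structures from $B\times B$ back to characteristic zero, where they serve to extract a coherent ``operator of rank one'' from $\sM\otimes\sM^\vee$. Its Chern character spans a line in the cohomology of $B$. Complex multiplication forces a certain central charge to vanish on this line. On the other hand, because our forms are definite, this central charge belongs to a stability condition, and it cannot vanish.

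\subsubsection{} The stability conditions that we need are due to Y.~Liu \cite{Liu}, and the $t$-structures on products to Abramovich and Polishchuk \cite{AP}. The description of the cohomology of an abelian variety as a spinor module is the one used in \cite{GLO}. Deformations of $t$-structures are studied by Genovese, Lowen and Van den Bergh \cite{GLV}, and also by Li, Macr\`i, Perry, Stellari and Zhao. We prove the version that we use in \S\ref{s:lifting}.

\subsection{Conventions}

\subsubsection{} A dg category is a presentable stable linear $\infty$-category. Functors between dg categories preserve colimits, and $\otimes$ is the Lurie tensor product. Operations on sheaves are derived. We write $\Coh(Y)\subset\QCoh(Y)$ for the bounded coherent complexes, and $\sA^\rev$ for $\sA$ with the reversed product.

\subsubsection{}\label{s:ind} Let $Y$ be smooth and projective over a field. A \emph{noetherian heart on $Y$} is the heart $\sC$ of a bounded $t$-structure on $\Coh(Y)$, all of whose objects are noetherian. It extends to a $t$-structure on $\QCoh(Y)$, compatible with filtered colimits, with heart $\Ind(\sC)$. The subcategory $\sC\subset\Ind(\sC)$ is closed under subquotients and extensions.

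The cohomology functors of this $t$-structure are jointly conservative. Indeed, for $G\in\Coh(Y)$ the functor $\Hom(G,-)$ has finite cohomological amplitude on $\sC$, by boundedness and Serre duality.

\section{Construction of the categories}

This section defines the categories $\sH_D$ and shows that they are invertible. It is organized as follows:
\begin{itemize}
\item In \S\ref{s:conv} we treat $\sH(A,\varphi)$ for general $(A,\varphi)$.
\item In \S\ref{s:split} we isolate the consequence of Morita triviality that we will contradict.
\item In \S\ref{s:ex} we write down the pairs $(A_D,\varphi_D)$.
\end{itemize}

\subsection{Twisted convolution}\label{s:conv}

\subsubsection{} Let $A$ be an abelian scheme over a field or a discrete valuation ring, and let $\varphi:A\to A^\vee$. Let $\sP^\varphi$ be the pullback of the Poincar\'e bundle whose restriction to $\{a\}\times A$ is $\varphi(a)$. We normalize biduality so that exchanging the two factors takes $\sP^\varphi$ to $\sP^{\varphi^\dagger}$. The homomorphism attached to a line bundle is then fixed by $\dagger$.

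The line bundle $\sP^\varphi$ is a biextension, and in particular a $2$-cocycle on $A$ with values in line bundles. It therefore defines a group structure on the stack $A\times B\Gm$. Under convolution, $\QCoh(A\times B\Gm)$ is a product of monoidal categories indexed by the weights of $\Gm$. The factor of weight $\pm1$ (according to conventions) is $\QCoh(A)$ with the product $*$. This is $\sH(A,\varphi)$. By construction,
\[
\sH(A,\varphi)^\rev\simeq\sH(A,\varphi^\dagger),\qquad
\sH(A,\varphi)\otimes\sH(A',\varphi')\simeq\sH(A\times A',\varphi\oplus\varphi').
\]

\subsubsection{} Put $\sH=\sH(A,\varphi)$. Left and right multiplication define a monoidal functor
\begin{equation}\label{eq:alpha}
\alpha:\sH\otimes\sH^\rev\to\End(\sH)\simeq\sH\otimes\sH^\vee,\qquad F\boxtimes G\mapsto F*(-)*G .
\end{equation}
We identify $\sH^\vee$ with $\QCoh(A)$ in the usual way. Then $\alpha$ is an integral transform on $\QCoh(A\times A)$. It preserves $\Coh$ and commutes with base change.

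\begin{proposition}\label{prop:invertible}
Suppose that the base is a field and that $\psi=\varphi-\varphi^\dagger$ is an isomorphism. Then $\alpha$ is an equivalence, and $\sH$ is invertible with inverse $\sH^\rev$.
\end{proposition}

\subsubsection{Proof} The product of the points $a,x,b$ is the point $a+x+b$ tensored with the line $\sP^\varphi_{a,x}\otimes\sP^\varphi_{a+x,b}$. Use the coordinates $(a,c=a+b)$ on the source of $\alpha$. On the target, with input $x$ and output $y$, use $(x,c=y-x)$. Then $\alpha$ is the integral transform, relative to $c$, whose kernel is the line bundle
\[
\sP^\varphi_{a,c-a}\otimes\sP^\psi_{a,x}\otimes\sP^\varphi_{x,c}.
\]
The outer factors are line bundles on the source and the target. The middle factor defines an equivalence by Mukai's theorem \cite{Mu}.

\medskip

It remains to see that $\sN=\QCoh(A)$ is a Morita equivalence between $\End(\sN)$ and $\Vect$. We use the criterion of \cite{BGO}, in the form given in \cite[\S4.2]{BLR}: if the coevaluation of a dualizable bimodule is an equivalence, and the evaluation has a continuous bilinear right adjoint, then the evaluation is fully faithful.

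Here the coevaluation is the equivalence $\End(\sN)\simeq\sN\otimes\sN^\vee$. Since $A$ is smooth and proper, $\End(\sN)$ is rigid. So $\sN^\vee\otimes_{\End(\sN)}\sN$ is compactly generated by the images of the compact objects of $\sN^\vee\otimes\sN$. The evaluation takes these to compact objects of $\Vect$, and hence has a continuous right adjoint. It is thus fully faithful. Being nonzero, it is an equivalence.

\qed[Proposition \ref{prop:invertible}]

\subsection{Splittings}\label{s:split}

\subsubsection{} By a \emph{splitting} of $\sH$ we mean a dualizable dg category $\sN$ and an equivalence
\[
\rho:\sH\simto\End(\sN)\simeq\sN\otimes\sN^\vee
\]
which intertwines the two multiplication functors. No higher coherence is required. A Morita equivalence $\sN$ between $\sH$ and $\Vect$ gives a splitting.

\subsubsection{}\label{s:perm} A splitting also identifies $\sH^\vee$ with $\sN^\vee\otimes\sN$. For $P,P'\in\sN$, $Q,Q'\in\sN^\vee$ and $x\in\End(\sN)$, we have
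\[
(P\boxtimes Q)\circ x\circ(P'\boxtimes Q')\simeq\langle Q,xP'\rangle\otimes(P\boxtimes Q').
\]
So under these identifications, $\alpha$ is the permutation of tensor factors
\begin{equation}\label{eq:perm}
P\boxtimes Q\boxtimes P'\boxtimes Q'\longmapsto P\boxtimes Q'\boxtimes Q\boxtimes P'.
\end{equation}
Note that the first factor stays in place.

\subsection{The definite examples}\label{s:ex}

\subsubsection{} Let $E_0$ be the supersingular elliptic curve over $\ol{\mathbf F}_2$. Its endomorphism ring is the Hurwitz order, which contains the quaternion units $\mathbf i,\mathbf j,\mathbf k$. Fix an embedding $\ol\bQ\subset\ol\bQ_2$.

We identify a power of an elliptic curve with its dual by the product polarization. Then $\dagger$ is the conjugate transpose of matrices, $\NS$ is the group of Hermitian matrices, and the ample classes are the positive definite ones.

\begin{construction}\label{con:examples}
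Let $D\equiv1\pmod4$ be prime. Write $D=d_1^2+d_2^2$, and put $\delta=d_1\mathbf i+d_2\mathbf k\in\End(E_0)$. Then
\[
\delta^2=-D,\qquad \mathbf j\delta=-\delta\mathbf j .
\]
By Deuring's lifting theorem \cite[Ch.~13, \S5]{La}, the pair $(E_0,\delta)$ is the reduction of a pair $(E_D,\delta)$ defined over $\ol\bQ$.

Since $4D-1\equiv3\pmod 8$, we can write $4D-1=x^2+y^2+z^2$. Put
\[
S=\begin{pmatrix}0&-x&-y&-z\\x&0&-z&y\\y&z&0&-x\\z&-y&x&0\end{pmatrix},\qquad S^2=1-4D,
\]
and let $S_+$ be the upper triangular part of $S$. We set
\[
A_D=E_D^4,\qquad\varphi_D=S_++\delta,\qquad\psi_D=\varphi_D-\varphi_D^\dagger=S+2\delta .
\]
\end{construction}

\begin{lemma}\label{lem:matrix}
The matrix $\psi_D$ has the following properties.
\begin{itemize}
\item[(a)] It is an automorphism of $A_D$.
\item[(b)] The matrix $\delta^{-1}\psi_D$ is Hermitian and positive definite.
\item[(c)] There is an automorphism $\gamma$ of $E_0^4$ with $\gamma^\dagger\psi_D\gamma=-\psi_D$ and $\gamma\delta=-\delta\gamma$.
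\end{itemize}
\end{lemma}

\subsubsection{Proof} We have $(S+2\delta)(S-2\delta)=S^2+4D=1$, which gives (a). The matrix $\delta^{-1}S$ is Hermitian with square $4-1/D<4$, so $2+\delta^{-1}S$ is positive definite. For (c), take $\gamma=\psi_D^{-1}\mathbf j$. It anticommutes with $\delta$, and since $\psi_D^\dagger=-\psi_D$,
\[
\gamma^\dagger\psi_D\gamma=-\mathbf j^{-1}\psi_D^{-1}\mathbf j=-\mathbf j^{-1}(S-2\delta)\mathbf j=-\psi_D .
\]

\qed[Lemma \ref{lem:matrix}]

\section{Lifting $t$-structures}\label{s:lifting}

This section makes no use of abelian varieties. It is organized as follows:
\begin{itemize}
\item In \S\ref{s:lift-statement} we state Proposition \ref{prop:lift}, which moves a noetherian heart from the special fiber of a smooth projective family to its geometric generic fiber.
\item In \S\ref{s:lift-proof} we prove it.
\item In \S\ref{s:kunneth} we record a K\"unneth formula.
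\end{itemize}

\subsection{Flat objects}\label{s:lift-statement}

\subsubsection{} Let $R$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ of characteristic zero, and algebraically closed residue field $\kappa$. Let $Y$ be smooth and projective over $R$, with special fiber $i:Y_\kappa\to Y$. Fix a noetherian heart $\sC$ on $Y_\kappa$.

Let $R'$ be the ring of integers of a finite extension of $K$ in $\ol K$. The special fiber of $Y_{R'}$ is again $Y_\kappa$. Call $F\in\Coh(Y_{R'})$ \emph{flat} if its restriction $F_\kappa$ belongs to $\sC$.

\begin{proposition}\label{prop:lift}
The objects $F_{\ol K}$, for all $R'$ and all flat $F\in\Coh(Y_{R'})$, form a noetherian heart on $Y_{\ol K}$.
\end{proposition}

\subsubsection{}\label{s:functorial} We call this heart the \emph{lift} of $\sC$. Its description has the following consequence. If an integral transform defined over $R$, or an external product, takes hearts to hearts on the special fibers, then it takes lifted hearts to lifted hearts.

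\subsection{Proof of Proposition \ref{prop:lift}}\label{s:lift-proof}

\subsubsection{} Let $\sT\subset\QCoh(Y)$ consist of the objects $G$ with $G[1/\pi]=0$. It is compactly generated by $i_*\sC$, and $i^!$ is conservative on it. Give $\sT$ the $t$-structure whose connective part is generated by $i_*\sC$. An object $G$ is coconnective if and only if $i^!G$ is coconnective for the $t$-structure of \S\ref{s:ind}. In particular, the $t$-structure on $\sT$ is compatible with filtered colimits.

The functor $i^!i_*$ is an extension of $\mathrm{id}[-1]$ by $\mathrm{id}$. Hence $i_*$ is $t$-exact, and it is fully faithful on hearts. Since $i_*i^!G$ is the fiber of $\pi:G\to G$, we have exact sequences
\begin{equation}\label{eq:bockstein}
0\to H^{n-1}(G)/\pi\to i_*H^n(i^!G)\to H^n(G)[\pi]\to0 .
\end{equation}
They show that $i_*$ identifies $\Ind(\sC)$ with the objects of $\sT^\heartsuit$ killed by $\pi$, and that the cohomology functors on $\sT$ are jointly conservative. Finally, every $M\in\sT^\heartsuit$ is the union of its subobjects $M[\pi^m]$. In particular, $M[\pi]=0$ implies $M=0$.

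\subsubsection{} Consider the functor
\[
\Coh(Y)\to\sT,\qquad F\mapsto F\otimes_RK/R .
\]
Its composite with $i^!$ is $i^*$. By the equivalence between torsion and complete complexes, together with Grothendieck's existence theorem, it identifies $\Coh(Y)$ with the full subcategory of those $G$ for which $i^!G$ is coherent.

By \eqref{eq:bockstein} and \S\ref{s:ind}, this condition says that almost all $H^n(G)$ vanish, and that all $H^n(G)[\pi]$ and $H^n(G)/\pi$ lie in $i_*\sC$. It is therefore stable under truncation. We obtain a bounded $t$-structure on $\Coh(Y)$, with heart $\sB\subset\sT^\heartsuit$. By \eqref{eq:bockstein} again, the flat objects are exactly the $\pi$-divisible objects of $\sB$, and for these $i_*M_\kappa=M[\pi]$.

\subsubsection{} The category $\Coh(Y_K)$ is obtained from $\Coh(Y)$ by inverting $\pi$ in the mapping complexes. So it inherits a bounded $t$-structure with heart $\sB[1/\pi]$.

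Let $M\in\sB$. The noetherian object $M/\pi$ is the union of the images of the $M[\pi^m]$. Thus $M=M[\pi^m]+\pi M$ for some $m$, and so $\pi^mM$ is divisible. It has the same generic fiber as $M$. Hence $\sB[1/\pi]$ consists of the generic fibers of flat objects.

The same applies over every $R'$. Base change preserves flat objects, so it is $t$-exact on generic fibers. Passing to the colimit, we get a bounded $t$-structure on $\Coh(Y_{\ol K})$ with the asserted heart.

\subsubsection{} It remains to check that this heart is noetherian. Let $M$ be flat. By the preceding paragraph, every subobject of $M_K$ comes from a divisible subobject $N\subset M$. This $N$ is unique, since a divisible object killed by a power of $\pi$ is zero. The quotient $M/N$ is also flat. It follows that the formation of $N$ commutes with base change to $R'$, and that the subobject $N_\kappa\subset M_\kappa$ is unchanged by it.

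We thus have an order-preserving map from the subobjects of $M_{\ol K}$ to those of $M_\kappa$. It is strictly increasing: if $N\subset N'$ are divisible and $N[\pi]=N'[\pi]$, then $(N'/N)[\pi]=0$, so $N=N'$. Since $M_\kappa$ is noetherian, so is $M_{\ol K}$.

\qed[Proposition \ref{prop:lift}]

\subsection{A K\"unneth formula}\label{s:kunneth}

\begin{lemma}\label{lem:kunneth}
Let $\sC,\sC',\sC''$ be noetherian hearts on $Y$, $Y'$ and $Y\times Y'$, over a field, with $\sC\boxtimes\sC'\subset\sC''$. For morphisms $f$ in $\QCoh(Y)$ and $f'$ in $\QCoh(Y')$, we have
\[
\operatorname{im}H^n(f\boxtimes f')\simeq\bigoplus_{a+b=n}\operatorname{im}H^a(f)\boxtimes\operatorname{im}H^b(f').
\]
\end{lemma}

\subsubsection{Proof} On hearts, $\boxtimes$ is exact in each variable. So it suffices to show that the natural map
\[
\bigoplus_{a+b=n}H^a(M)\boxtimes H^b(M')=\bigoplus_{a+b=n}H^n(\tau^{\le a}M\boxtimes\tau^{\le b}M')\to H^n(M\boxtimes M')
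\]
is an isomorphism. We may assume that $M$ and $M'$ are coherent.

The maps to $H^n(\tau^{\ge a}M\boxtimes\tau^{\ge b}M')$ provide a left inverse. For surjectivity, note that $H^n(\tau^{\le a}M\boxtimes\tau^{\le b}M')$ maps isomorphically to $H^n(H^a(M)[-a]\boxtimes M')$. So its image and that of $H^n(\tau^{\le a-1}M\boxtimes M')$ generate $H^n(\tau^{\le a}M\boxtimes M')$. Now use induction on $a$.

\qed[Lemma \ref{lem:kunneth}]

\section{The special fiber}

We now study the categories $\sH_D$ in characteristic $2$. This section is organized as follows:
\begin{itemize}
\item In \S\ref{s:special-split} we fix notation and construct a splitting.
\item In \S\ref{s:spinors} we compute its effect on cohomology, and find a functional which vanishes on all homogeneous Chern characters.
\item In \S\ref{s:heart} we find a noetherian heart on whose nonzero objects this functional never vanishes.
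\end{itemize}

\subsection{A splitting in characteristic two}\label{s:special-split}

\subsubsection{}\label{s:setup} For the rest of the paper, fix a field $k\supset\ol\bQ$ and integers $n_D$, almost all zero but not all zero. Choose an algebraically closed field $\kappa$ of characteristic $2$ so large that $k$ embeds over $\ol\bQ$ into an algebraic closure $\ol K$ of $W(\kappa)[1/2]$. Choose a finite extension $R$ of $W(\kappa)$ over which the pairs $(E_D,\delta)$ with $n_D\neq0$ are defined and have good reduction.

Let $(A,\varphi)$ be the product, over these $D$, of $|n_D|$ copies of $(A_D,\varphi_D)$ if $n_D>0$, and of $(A_D,\varphi_D^\dagger)$ if $n_D<0$. We regard it as defined over $R$. Put
\[
\psi=\varphi-\varphi^\dagger,\qquad X=A\times A,\qquad\sH=\sH(X,\varphi\oplus\varphi),\qquad B=A_\kappa .
\]
The class of $\sH_{\ol K}$ in $\Br_2(\ol K)$ is $2\sum n_D[\sH_D]$.

\begin{construction}\label{con:rho}
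The category $\sH_\kappa$ has a splitting
\[
\rho:\sH_\kappa\simto\End(\QCoh(B))\simeq\QCoh(B\times B).
\]
\end{construction}

\subsubsection{} Let $\gamma$ be the automorphism of $B$ given on each block by Lemma \ref{lem:matrix}(c). Then $\varphi'=\gamma^\dagger\varphi^\dagger\gamma$ satisfies $\varphi'-\varphi'^\dagger=\psi$. So $\varphi'-\varphi$ is symmetric, and there is a line bundle $L_0$ on $B$ with
\[
\sP^{\varphi'}\simeq\sP^\varphi\otimes m^*L_0\otimes(L_0\boxtimes L_0)^{-1}.
\]
By the projection formula, $F\mapsto\gamma_*(F\otimes L_0)$ is an equivalence $\sH(B,\varphi)\to\sH(B,\varphi^\dagger)$ intertwining the products. We let $\rho$ be the composite
\[
\sH(B,\varphi)\otimes\sH(B,\varphi)\simto\sH(B,\varphi)\otimes\sH(B,\varphi)^\rev\xrightarrow{\eqref{eq:alpha}}\End(\QCoh(B)).
\]
Up to a line bundle on $X_\kappa$, its kernel is described as follows. The point $(a,b)$ acts by tensoring with a line bundle $\xi\in B^\vee$ and translating by $t\in B$, where
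\begin{equation}\label{eq:coordinates}
t=a+\gamma b,\qquad\xi=\varphi(a)+\varphi^\dagger(\gamma b).
\end{equation}
Since $\psi$ is invertible, these formulas define an isomorphism $X_\kappa\simeq B\times B^\vee$.

\qed[Construction \ref{con:rho}]

\subsection{Spinors}\label{s:spinors}

\subsubsection{} Single out one prime $D$ with $n_D\ne0$. Write $A=A_1\times A_2$ and $B=B_1\times B_2$, where $A_1=E_D^N$ collects the factors belonging to $D$. Let $\varphi_1,\psi_1$ be the corresponding blocks of $\varphi,\psi$, and put
\[
\beta=\tfrac12(\varphi_1+\varphi_1^\dagger),\qquad h=\tfrac12\delta^{-1}\psi_1\qquad\text{in }\NS(B_1)_\bQ .
\]
By Lemma \ref{lem:matrix}(b), either $h$ or $-h$ is ample.

We use cohomology with coefficients in $\ol\bQ_\ell$ for an odd prime $\ell$, and fix $\lambda\in\ol\bQ_\ell$ with $\lambda^2=-D$. Set
\[
\omega_\pm=\beta\pm\lambda h\in H^2(B_1).
\]

\subsubsection{} We identify $H^*(X_{\ol K})$ with $H^*(X_\kappa)$ by specialization, and with homology by Poincar\'e duality. Decompose
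\[
H_1(X_\kappa)=W_+\oplus W_-\oplus W_0,
\]
where $W_\pm$ are the eigenspaces of $\delta$ on $H_1(B_1\times B_1)$ with eigenvalues $\pm\lambda$, and $W_0=H_1(B_2\times B_2)$. Give the three summands the \emph{weights} $1,-1,0$. This grades $H^*(X_\kappa)\simeq\Lambda^*H_1(X_\kappa)$. The fundamental class has weight zero, so cup product and $m_*$ respect weights.

\begin{lemma}\label{lem:weight}
Every algebraic class on a power of $X_{\ol K}$ has weight zero.
\end{lemma}

\subsubsection{Proof} On a product of complex elliptic curves, the ring of Hodge classes is generated by divisors \cite{Im}. So it suffices to treat divisor classes. The curves $E_D$ are pairwise non-isogenous, so such a class is a sum of classes pulled back from the isotypic factors. A divisor class on a power of $E_D$ is a Hermitian matrix commuting with $\delta$, so $\delta^*$ acts on it by $\delta^\dagger\delta=D$. On classes in $H^2$ of weight $\pm2$, it acts by $\lambda^2=-D$.

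\qed[Lemma \ref{lem:weight}]

\subsubsection{} Integral transforms act on cohomology through the Chern characters of their kernels. In this way $*$ makes $H^*(X_\kappa)$ an algebra. By Lemma \ref{lem:weight}, applied to the class of $\sP^{\varphi\oplus\varphi}$, it is graded by weights. Construction \ref{con:rho} gives an isomorphism of algebras
\[
\rho:H^*(X_\kappa)\simto\End(V),\qquad V=H^*(B)=V_1\otimes V_2,\qquad V_j=H^*(B_j).
\]

\begin{proposition}\label{prop:spinor}
There are a grading on $V_1$ and a sign $\epsilon$ with the following properties.
\begin{itemize}
\item[(a)] If $V_2$ is placed in weight zero, then $\rho$ respects the gradings.
\item[(b)] If $G\in\Coh(B_1)$ and $\ch(G)$ is homogeneous, then
\[
Z(G):=\int_{B_1}e^{\epsilon\omega_-}\ch(G)=0 .
\]
\end{itemize}
\end{proposition}

\subsubsection{Proof} Use \eqref{eq:coordinates} to write $H_1(X_\kappa)=H_1(B)\oplus H_1(B^\vee)$. Twisting by a line bundle has no effect on classes in $H_1$. So the first summand acts on $V$ by the Pontryagin product, that is, by the contractions $\iota_t$. The second acts by cup product with its Fourier transform, which is $H^1(B)$. Both identifications hold up to a sign. These operators generate $\End(V)$ as a Clifford algebra.

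\medskip

Let $(a,b)\in W_\pm$. Since $\gamma$ anticommutes with $\delta$, the vectors $a$ and $\gamma b$ are the components of $t=a+\gamma b$ in the eigenspaces of $\delta$ with eigenvalues $\pm\lambda$ and $\mp\lambda$. Hence $t\in H_1(B_1)$ is arbitrary, and
\[
\xi=\varphi_1\Big(\frac{1\pm\delta/\lambda}{2}\Big)t+\varphi_1^\dagger\Big(\frac{1\mp\delta/\lambda}{2}\Big)t=(\beta\pm\lambda h)t .
\]
The homomorphism attached to a divisor class acts on $H_1$ by contraction with that class, again up to a sign. We conclude that there is one sign $\epsilon$ such that $W_\pm$ acts on $V_1$ by the operators
\[
\iota_t+\epsilon\,(\iota_t\omega_\pm)\wedge(-)=e^{-\epsilon\omega_\pm}\circ\iota_t\circ e^{\epsilon\omega_\pm},\qquad t\in H_1(B_1).
\]

\subsubsection{} Thus $W_+$ and $W_-$ are complementary isotropic subspaces of $H_1(B_1)\oplus H^1(B_1)$, and $W_+$ kills the vector $v=e^{-\epsilon\omega_+}$. The spinor module therefore decomposes as
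\[
V_1=\bigoplus_r\Lambda^r(W_-)\cdot v .
\]
Give the $r$-th summand weight $-r$. Then $\rho$ respects weights on the generators $H_1(X_\kappa)$, which proves (a).

\medskip

The functional $\int e^{\epsilon\omega_-}(-)$ kills $W_-\cdot V_1$, because $\int\iota_t(-)=0$. So if $\ch(G)$ is homogeneous and $Z(G)\ne0$, then $\ch(G)$ is a nonzero multiple of $v$. The multiple is the rank of $G$, and we find
\[
c_1(G)\cdot h^{N-1}=-\epsilon\operatorname{rk}(G)\big(\beta\cdot h^{N-1}+\lambda h^N\big).
\]
The left side is rational. The right side is not, as $h^N\neq0$. This proves (b).

\qed[Proposition \ref{prop:spinor}]

\subsection{A heart with nonvanishing central charge}\label{s:heart}

\subsubsection{} The following is the only step which uses that $h$ is definite, and not just nondegenerate.

\begin{proposition}\label{prop:heart}
There is a noetherian heart $\sC$ on $B_1$ such that $Z(G)\ne0$ for every nonzero $G\in\sC$.
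\end{proposition}

\subsubsection{} We recall three results about a smooth projective variety $Y$ over the algebraically closed field $\kappa$.
\begin{itemize}
\item[(i)] (Liu \cite{Liu}.) Suppose that $Y$ has a stability condition whose central charge $Z'$ takes values in $\bQ+i\bQ$. Let $C$ be a smooth projective curve, and let $p:Y\times C\to Y$ be the projection. For $F\in\Coh(Y\times C)$, write
\[
Z'\big(p_*(F\otimes\mathscr O_C(n))\big)=(an+b)+i(cn+d),
\]
where $\mathscr O_C(1)$ has degree one. Then for all positive rational $s,t$ there is a stability condition on $Y\times C$ with central charge $(sc+b)+i(d-ta)$.
\item[(ii)] (\cite[Proposition 5.0.1]{AP}.) If the central charge of a stability condition has discrete image, then its heart is noetherian.
\item[(iii)] (\cite[Theorem 3.5.1]{P2}.) A noetherian heart on $Y$ is preserved by any smooth connected algebraic group acting on $Y$.
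\end{itemize}

\subsubsection{Proof of Proposition \ref{prop:heart}} The values of $Z$ lie in $\bQ(\lambda)$, and their vanishing is unaffected by $\lambda\mapsto-\lambda$. So it suffices to treat $\int e^{\beta'-\lambda h'}\ch$, for arbitrary $\beta',h'\in\NS(E_0^N)_\bQ$ with $h'$ ample.

\medskip

Suppose first that $\beta'=0$ and $h'=r\Theta$, where $r$ is a positive rational number and $\Theta$ is the product polarization. Write
\[
-\int e^{-\lambda r\Theta}\ch=Z_0+\lambda Z_1,
\]
with $Z_0,Z_1$ rational. We claim that $Z_0+iZ_1$ is the central charge of a stability condition on $E_0^N$. This is clear for $N=0$. Passing from $N-1$ to $N$ amounts to substituting $n=-\lambda r$ in $(an+b)+\lambda(cn+d)$, which gives
\[
(rDc+b)+\lambda(d-ra).
\]
So the claim follows from (i) with $(s,t)=(rD,r)$. The denominators of $Z_0$ and $Z_1$ are bounded, so the heart is noetherian by (ii). A central charge does not vanish on nonzero objects of its heart, so this case is proved.

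\subsubsection{} In general, $h'$ is a positive definite Hermitian form over the definite quaternion algebra $\End(E_0)_\bQ$. It can be diagonalized, and every positive rational number is a reduced norm. So there is an isogeny $g:E_0^N\to E_0^N$ with $g^*h'=r\Theta$. After multiplying $g$ by an integer, we may assume that $g^*\beta'$ is the class of a line bundle. Twisting the heart of the previous paragraph by the inverse of this line bundle, we get a noetherian heart $\sC'$ which works for $g^*(\beta'-\lambda h')$.

Give the target of $g$ the $t$-structure on $\QCoh$ whose connective part is generated by $g_*\sC'$. The canonical bundles are trivial, so $g^*\simeq g^!$ is left $t$-exact. The functor $g^*g_*$ is Pontryagin convolution with $\mathscr O_{\ker g}$, hence an iterated extension of translations. By (iii) it preserves $\sC'$, so $g^*$ is also right $t$-exact.

Since $g$ is faithfully flat, $g^*$ is conservative and detects coherence. It follows that $\sC=\{G:g^*G\in\sC'\}$ is a noetherian heart. Finally,
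\[
\deg(g)\int e^{\beta'-\lambda h'}\ch(G)=\int e^{g^*(\beta'-\lambda h')}\ch(g^*G)\neq0
\]
for every nonzero $G\in\sC$.

\qed[Proposition \ref{prop:heart}]

\section{Proof of Theorem \ref{thm:main}}

We keep the notation of \S\ref{s:setup}. If $\sum n_D[\sH_D]$ were zero in $\Br_2(k)$, then $\sH_{\ol K}$ would be Morita trivial. So it is enough to show that $\sH_{\ol K}$ has no splitting. The argument has three steps:
\begin{itemize}
\item In \S\ref{s:three} we put $t$-structures on $\sH_{\ol K}$ and its dual for which $\alpha$ is $t$-exact.
\item In \S\ref{s:rank-one} we use a hypothetical splitting to produce a coherent operator of rank one.
\item In \S\ref{s:end} we show that its Chern character contradicts Proposition \ref{prop:spinor}.
\end{itemize}

\subsection{Three $t$-structures}\label{s:three}

\subsubsection{} Let $\sC$ be as in Proposition \ref{prop:heart}. Let $T$ be a smooth projective variety over $\kappa$ with an ample line bundle $L_T$, and let $p:B_1\times T\to B_1$ be the projection. By \cite[Theorem 2.6.1]{AP},
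\[
\sC_T=\{F\in\Coh(B_1\times T):p_*(F\otimes L_T^n)\in\sC\text{ for all }n\gg0\}
\]
is a noetherian heart.

Fix ample line bundles $L$ on $B$ and $L_2$ on $B_2$, and polarize products by external products. Taking $T=B_2\times B$ and $T=B_2\times B^3$, we get noetherian hearts $\sC^{(2)}$ on $B^2$ and $\sC^{(4)}$ on $B^4$. Permutations of the last three factors of $B^4$ preserve $\sC^{(4)}$. By Serre vanishing, the external product of an object of $\sC^{(2)}$ with a coherent sheaf on $B^2$ lies in $\sC^{(4)}$.

\subsubsection{}\label{s:exact} The splitting $\rho$ identifies both $\sH_\kappa$ and $\sH_\kappa^\vee$ with $\QCoh(B^2)$. Proposition \ref{prop:lift}, applied to $X$, gives three $t$-structures:
\begin{itemize}
\item $\tau_1$ on $\sH_{\ol K}$, lifted from $\sC^{(2)}$;
\item $\tau_2$ on $\sH_{\ol K}$, lifted from coherent sheaves on $B^2$;
\item $\tau_3$ on $\sH_{\ol K}^\vee$, lifted from coherent sheaves on $B^2$.
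\end{itemize}
Likewise, applying it to $X\times X$, we lift $\sC^{(4)}$ to the source and to the target of
\[
\alpha:\sH_{\ol K}\otimes\sH_{\ol K}\simto\sH_{\ol K}\otimes\sH_{\ol K}^\vee .
\]

On the special fiber, $\alpha$ is the permutation \eqref{eq:perm} of the last three factors of $B^4$. So $\alpha$ is $t$-exact, by \S\ref{s:functorial}. For the same reason, Lemma \ref{lem:kunneth} applies to the pair $(\tau_1,\tau_2)$ in the source and to the pair $(\tau_1,\tau_3)$ in the target.

\subsection{A coherent operator of rank one}\label{s:rank-one}

\begin{proposition}\label{prop:rank-one}
Suppose that $\sH_{\ol K}$ has a splitting. Then there are nonzero coherent objects $I,J,J'$, in the hearts of $\tau_1,\tau_2,\tau_3$ respectively, such that
\[
\alpha(I\boxtimes J)\simeq I\boxtimes J'.
\]
\end{proposition}

\subsubsection{}\label{s:compact} We use two facts about a dualizable dg category $\sM$, for which see \cite[\S1]{Ef}.
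\begin{itemize}
\item[(i)] $\sM$ admits a fully faithful functor, with continuous right adjoint, to a compactly generated category. A morphism in $\sM$ is called \emph{compact} if its image factors through a compact object. This does not depend on the choice of such a functor.
\item[(ii)] $\sM$ is generated under colimits by the colimits of sequences of compact morphisms.
\end{itemize}
The tensor product of two functors as in (i) is again of that kind. Hence the external product of two compact morphisms is compact.

\subsubsection{Proof of Proposition \ref{prop:rank-one}} Let $\sH_{\ol K}\simeq\sM\otimes\sM^\vee$ be a splitting. Choose sequences of compact morphisms
\[
P_1\to P_2\to\cdots\ \text{ in }\sM,\qquad Q_1\to Q_2\to\cdots\ \text{ in }\sM^\vee,
\]
with nonzero colimits $P$ and $Q$. The object $P\boxtimes Q$ is nonzero, as it is the functor $\langle Q,-\rangle\otimes P$. By \S\ref{s:ind}, it has nonzero cohomology for both $\tau_1$ and $\tau_2$. Cohomology commutes with filtered colimits. So for large $j$, the transition map
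\[
f:P_j\boxtimes Q_j\to P_{j+1}\boxtimes Q_{j+1}
\]
is nonzero on cohomology for both $t$-structures. Let $f'$ be the transition map $Q_j\boxtimes P_j\to Q_{j+1}\boxtimes P_{j+1}$ in $\sH_{\ol K}^\vee$. Applying \S\ref{s:perm} to the splitting $\sM$, we get
\begin{equation}\label{eq:ff}
\alpha(f\boxtimes f)\simeq f\boxtimes f'.
\end{equation}

\subsubsection{} Put
\[
I^a=\operatorname{im}H^a_{\tau_1}(f),\qquad J^b=\operatorname{im}H^b_{\tau_2}(f),\qquad J'^{\,b}=\operatorname{im}H^b_{\tau_3}(f').
\]
By \S\ref{s:compact}, the maps $f$ and $f'$ factor through coherent complexes on $X_{\ol K}$. So the objects above are subquotients of the cohomology objects of coherent complexes. The three hearts are noetherian, so these objects are coherent, and almost all of them vanish.

From \eqref{eq:ff}, \S\ref{s:exact} and Lemma \ref{lem:kunneth}, we obtain for every $n$ an isomorphism
\[
\alpha\Big(\bigoplus_{a+b=n}I^a\boxtimes J^b\Big)\simeq\bigoplus_{a+b=n}I^a\boxtimes J'^{\,b}.
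\]
Some $I^a$ and some $J^b$ are nonzero. Since $\alpha$ is an equivalence, some $J'^{\,b}$ is nonzero too. Let $I,J,J'$ be the nonzero terms of highest degree in the three families. The largest $n$ for which the two sides are nonzero gives $\alpha(I\boxtimes J)\simeq I\boxtimes J'$.

\qed[Proposition \ref{prop:rank-one}]

\subsection{End of the proof}\label{s:end}

\subsubsection{} Suppose that $I,J,J'$ as in Proposition \ref{prop:rank-one} exist. Choose flat models for them over a finite extension of $R$, and view the special fibers $I_\kappa,J_\kappa,J'_\kappa$ as objects of $\Coh(B^2)$. They are nonzero, because $X$ is proper. The object $I_\kappa$ lies in $\sC^{(2)}$, and $J_\kappa$ is a sheaf.

Let $c,c',c''\in V\otimes V$ be their Chern characters. Chern characters commute with specialization. So Proposition \ref{prop:rank-one} and \eqref{eq:perm} give the identity
\begin{equation}\label{eq:tensor}
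c_{12}\,c'_{34}=c_{14}\,c''_{23}\qquad\text{in }V^{\otimes4}=H^*(B^4),
\end{equation}
where the subscripts indicate the factors.

\subsubsection{} Choose $n$ so that
\begin{itemize}
\item $\chi\big(J_\kappa\otimes(L\boxtimes L)^n\big)\neq0$, and
\item $G=p_*\big(I_\kappa\otimes(L_2\boxtimes L)^n\big)$ is a nonzero object of $\sC$.
\end{itemize}
This is possible. For all large $n$, the first condition holds and $G$ lies in $\sC$. Moreover, $G$ cannot vanish for all large $n$, since $I_\kappa\ne0$ and $L_2\boxtimes L$ is ample.

Let $\nu=\int_B\ch(L^n)\cdot(-)$. Applying $\nu$ to the third and fourth factors of \eqref{eq:tensor}, we find
\[
\chi\big(J_\kappa\otimes(L\boxtimes L)^n\big)\cdot c=u\otimes w,\qquad u=(1\otimes\nu)(c),\quad w=(1\otimes\nu)(c'').
\]
By Riemann--Roch, $\ch(G)\in V_1$ is obtained from $u\in V_1\otimes V_2$ by applying $\int_{B_2}\ch(L_2^n)\cdot(-)$ to the second factor. By Proposition \ref{prop:heart} we have $Z(G)\ne0$. In particular $u\ne0$, and so $c\ne0$. Thus $c$, as an operator on $V$, has rank one, and its image is spanned by $u$.

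\subsubsection{} This operator is $\rho(\ch(I))$, and $\ch(I)$ is an algebraic class on $X_{\ol K}$. By Lemma \ref{lem:weight} and Proposition \ref{prop:spinor}(a), it preserves the grading of $V$. Its image is therefore a graded subspace, which means that $u$ is homogeneous.

Since $V_2$ has weight zero, $\ch(G)$ is homogeneous as well. Proposition \ref{prop:spinor}(b) now gives $Z(G)=0$, a contradiction.

\qed[Theorem \ref{thm:main}]

\end{document}
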